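\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rank}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title{Selberg integrals and integral linearity of the genus two mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The braid groups and the mapping class group of genus two are known to be linear over a ring of Laurent polynomials. We prove that the mapping class group of genus two, that of the sphere with six punctures, and the braid group on five strands are linear over the integers. The representations come from the monodromy of a triple integral of Selberg type with exponents $\pm1/2$. Their faithfulness follows from a general theorem: a complex variation of Hodge structure of weight three and of Calabi-Yau type has faithful monodromy whenever its Weil-Petersson metric is complete.
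\end{abstract}
\tableofcontents

\section*{Introduction}
Bigelow \cite{Big} and Krammer \cite{Kra} proved that the braid groups $B_n$ are linear, using one of the representations which Lawrence \cite{Law} had constructed from the twisted homology of configuration spaces. Bigelow-Budney \cite{BB} and Korkmaz \cite{Kor} deduced the linearity of the mapping class group of genus two; see \cite{Mar} for a survey of the linearity problem. These representations depend on two parameters, and the proofs of faithfulness read off an extreme power of an indeterminate. They give no information once both parameters are algebraic numbers. As far as we know, it has remained open whether the mapping class group of genus two can be embedded in $\mathrm{GL}_N(\mathbb{Z})$, or even in $\mathrm{GL}_N(\mathbb{Q})$.

Algebraic geometry, on the other hand, supplies many integral representations of these groups as monodromy representations, but the classical ones have large kernels. The kernel of the action on the homology of a curve of genus two is a free group of infinite rank \cite{Mes}, and the lattices of Deligne-Mostow \cite{DM} in dimension at least two kill powers of some Dehn twists.

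In this paper we find a monodromy representation without kernel. Let $\Mod_{g,n}$ be the mapping class group of the closed oriented surface of genus $g$ with $n$ marked points, and let $\PMod_{g,n}$ be the subgroup fixing each marked point.

\begin{thm}[Integral linearity]\label{thm:A}
Each of the groups $\Mod_{2,0}$, $\Mod_{0,6}$ and $B_5$ embeds in $\mathrm{GL}_N(\mathbb{Z})$ for some $N$. The embeddings can be chosen so that all Dehn twists are quasi-unipotent.
\end{thm}

Let us describe the representation. We write a point of the moduli space $M_{0,6}$ as $(z_1,\ldots,z_6)$ with $z_1=0$, $z_5=1$, $z_6=\infty$, and consider the integral of Selberg type
\begin{equation}\label{eq:selberg}
\int\prod_{1\le a<b\le3}(u_a-u_b)^{1/2}\prod_{a=1}^{3}\prod_{i=1}^{5}(u_a-z_i)^{-1/2}\,du_1du_2du_3
\end{equation}
on the space of unordered triples $\{u_1,u_2,u_3\}$. The corresponding twisted cohomology groups form a local system $\cE$ on $M_{0,6}$. It is a spherical version of the third Lawrence representation at a fourth root of unity. It is also a direct summand of a threefold iteration of the Euler transform, the operation behind the constructions of Long-Moody \cite{Lon} and Katz \cite{Kat2}.

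\begin{thm}[Faithfulness of the Selberg monodromy]\label{thm:B}
The local system $\cE$ has rank $20$, and its monodromy is an injective homomorphism
\[
\PMod_{0,6}=\pi_1(M_{0,6})\longrightarrow \mathrm{GL}_{20}(\mathbb{Z}[\sqrt{-1}]).
\]
\end{thm}

We shall not compute any monodromy matrix. Instead we prove the following criterion, in which no real or integral structure is assumed.

\begin{thm}\label{thm:C}
Let $\cH=\cH^{3,0}\oplus\cH^{2,1}\oplus\cH^{1,2}\oplus\cH^{0,3}$ be a polarized complex variation of Hodge structure on a connected complex manifold $X$. Suppose the following.
\begin{enumerate}
\item The bundle $\cH^{3,0}$ has rank one, and the Higgs field $T_X\otimes\cH^{3,0}\to\cH^{2,1}$ is an isomorphism.
\item The K\"ahler metric given by the curvature of $\cH^{3,0}$ is complete.
\end{enumerate}
Then the universal cover of $X$ is contractible and the monodromy representation of $\cH$ is faithful.
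\end{thm}

The model for this theorem is the argument of Deligne-Mostow, where $\cH^{1,2}=\cH^{0,3}=0$ and a complete local isometry to the ball is a covering; see also Deroin-March\'e \cite{DMa} for uniformizations by quantum representations. Over Riemann surfaces, Filip \cite{Fil} obtained faithful monodromy in higher weight from the nonvanishing of one component of the Higgs field, by gradient estimates for flat sections. Complete spacelike surfaces in pseudo-hyperbolic spaces were used for surface groups by Collier-Tholozan-Toulisse \cite{CTT} and Li-Zhang \cite{LZ}; see also Yu-Zhang \cite{YZ}. We borrow both ideas.

In our situation $X$ is too small for these arguments, because the polarization is negative on $\cH^{0,3}$ as well as on $\cH^{2,1}$. We therefore replace $X$ by the bundle of positive lines in $\cH^{3,0}\oplus\cH^{0,3}$. This bundle is spacelike provided that the last component of the Higgs field is dominated by the first one, with constant exactly $1$. We prove this inequality by the method of the Schwarz lemma of Yau \cite{Yau} and Royden \cite{Roy}. For moduli of Calabi-Yau threefolds, Lu \cite{Lu} had used completeness in a similar way to bound the middle component, the Yukawa coupling.

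Section \ref{sec:vhs} contains the proof of Theorem \ref{thm:C}. Its two hypotheses are verified for the pure part of $\cE$ in Sections \ref{sec:selberg} and \ref{sec:complete}, and Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{sec:groups}. Our results do not cover $B_n$ for $n\ge6$; see Remark \ref{rem:limit}.

\section{Complete variations of Hodge structure of weight three}\label{sec:vhs}
Throughout this section $X$ is a connected complex manifold and $T_X$ is its holomorphic tangent bundle.

\subsection{Weil-Petersson metric}
Let us recall the basic formulas, for which we refer to \cite{Sch} and \cite{Sim}. A polarized complex variation of Hodge structure of weight three is a flat bundle $(\cH,\nabla)$ with a flat Hermitian form $h$ and a smooth $h$-orthogonal decomposition
\[
\cH=\cH_0\oplus\cH_1\oplus\cH_2\oplus\cH_3,\qquad \cH_j:=\cH^{3-j,j},
\]
such that $(-1)^jh$ is positive definite on $\cH_j$ and $\nabla=D+\theta+\theta^*$. Here the connection $D$ preserves each $\cH_j$, the Higgs field $\theta$ is a $(1,0)$-form raising $j$ by one, and $\theta^*$ is a $(0,1)$-form lowering $j$ by one.

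We write $\langle\,,\rangle$ and $|\cdot|$ for the Hodge metric $\bigoplus(-1)^jh|_{\cH_j}$. Then $D$ is the Chern connection of a holomorphic structure on $\cH_j$, and $\theta$ is holomorphic. For $\xi,\zeta\in T_{X,x}$, the operators $\theta_\xi$ and $\theta_\zeta$ commute, and $\theta^*_\xi:=\theta^*(\bar\xi)$ is the adjoint of $\theta_\xi$.

For a smooth function $f$ we put $\square_\xi f:=\partial\bar\partial f(\xi,\bar\xi)$. A unit vector $v$ in the fiber at $x$ of a Hermitian holomorphic bundle extends to a local holomorphic section $\tilde v$ whose covariant derivative vanishes at $x$. We call $\tilde v$ a \emph{normal extension}. It satisfies
\[
\square_\xi\log|\tilde v|^2=-R_\xi(v),\qquad R_\xi(v):=\langle R(\xi,\bar\xi)v,v\rangle,
\]
where $R$ is the curvature. For the Hodge bundles, Griffiths' formula reads
\begin{equation}\label{eq:curv}
R_\xi(v)=|\theta_\xi v|^2-|\theta^*_\xi v|^2\qquad(v\in\cH_j).
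\end{equation}

\begin{dfn}[Calabi-Yau type]\normalfont
We say that $\cH$ is of \emph{Calabi-Yau type} if $\cH_0$ has rank one and $\theta\colon T_X\otimes\cH_0\to\cH_1$ is an isomorphism. The \emph{Weil-Petersson metric} $g$ on $X$ is then defined by $|\xi|:=|\theta_\xi\omega|$ for a unit vector $\omega\in\cH_0$.
\end{dfn}

In the rest of this section $\cH$ is of Calabi-Yau type. By (\ref{eq:curv}), a local holomorphic generator $\Omega$ of $\cH_0$ satisfies
\begin{equation}\label{eq:potential}
|\xi|^2=-\square_\xi\log|\Omega|^2,
\end{equation}
so $g$ is K\"ahler. Since $T_X\cong\mathrm{Hom}(\cH_0,\cH_1)$ holomorphically and isometrically, we also have
\begin{equation}\label{eq:bisec}
R_\xi(\zeta)=|\theta_\xi\theta_\zeta\omega|^2-|\langle\xi,\zeta\rangle|^2-1\ \ge\ -2
\end{equation}
for unit vectors $\xi,\zeta\in T_{X,x}$ and $\omega\in\cH_{0,x}$.

\subsection{Schwarz lemma}
The following form of the maximum principle will be used twice.

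\begin{lmm}\label{lem:max}
Let $G\colon X\to[0,\infty)$ be continuous. Suppose that for every $x$ with $G(x)>0$ there are a unit vector $\xi\in T_{X,x}$ and a smooth function $\tilde G$ near $x$ such that
\[
0<\tilde G\le G,\qquad \tilde G(x)=G(x),\qquad \square_\xi\log\tilde G\ge 2G(x)-2.
\]
Then $G\le1$ in each of the following cases.
\begin{enumerate}
\item The metric $g$ is complete.
\item There is a smooth function $\Psi$, bounded from below, such that $\square_\xi\Psi=|\xi|^2$ for all $\xi$, and $Ge^{-\varepsilon\Psi}$ tends to $0$ at infinity for every $\varepsilon>0$.
\end{enumerate}
\end{lmm}
\begin{proof}
Consider the first case. Take $x_0$ with $G(x_0)>0$ and let $r$ be the distance from $x_0$. By (\ref{eq:bisec}) the bisectional curvature is bounded from below. The comparison theorem for the complex Hessian (see \cite{Roy}, \cite{LW}) therefore gives a constant $C$ with the following property: near any point $x$ there is a smooth function $s\ge r^2$ with $s(x)=r(x)^2$ and
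\[
|\partial s(\xi)|\le Cr(x),\qquad \square_\xi s\le C(1+r(x))
\]
for unit vectors $\xi$ at $x$. For $\varrho\ge1$, the function $(\varrho^2-r^2)^2G$ on the compact set $\{r\le\varrho\}$ has a positive maximum at a point $x$ with $r(x)<\varrho$. Then $(\varrho^2-s)^2\tilde G$ has a local maximum at $x$. Applying $\square_\xi$ to its logarithm, we obtain
\[
2G(x)-2\le\frac{2C(1+\varrho)}{\varrho^2-r(x)^2}+\frac{2C^2\varrho^2}{(\varrho^2-r(x)^2)^2}.
\]
Hence $\varrho^4G(x_0)\le\varrho^4+O(\varrho^3)$, and we let $\varrho\to\infty$.

In the second case, unless $G=0$, the function $Ge^{-\varepsilon\Psi}$ has a positive maximum at some $x$. There we have $0\ge\square_\xi(\log\tilde G-\varepsilon\Psi)\ge2G(x)-2-\varepsilon$. Thus $Ge^{-\varepsilon\Psi}\le(1+\varepsilon/2)e^{-\varepsilon\inf\Psi}$ everywhere, and we let $\varepsilon\to0$.
\end{proof}

\begin{prp}\label{prp:schwarz}
If $g$ is complete, then $|\theta^*_\xi\eta|\le|\xi||\eta|$ for all $\xi\in T_{X,x}$ and $\eta\in\cH_{3,x}$.
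\end{prp}
\begin{proof}
We may assume that $\cH_2$ and $\cH_3$ are nonzero. Let $G(x)$ be the maximum of $|\langle\theta_\xi e,\eta\rangle|^2$ over unit vectors $\xi\in T_{X,x}$, $e\in\cH_{2,x}$, $\eta\in\cH_{3,x}$. We have to show $G\le1$.

Suppose that $G(x)=\lambda^2$ with $\lambda>0$, and choose unit vectors with $\langle\theta_\xi e,\eta\rangle=\lambda$. By maximality,
\[
\theta_\xi e=\lambda\eta,\qquad\theta_\xi^*\eta=\lambda e.
\]
Let $\omega\in\cH_{0,x}$ be a unit vector. We claim that
\begin{equation}\label{eq:key}
|\theta_\xi^*e|\le|\theta_\xi^2\omega|.
\end{equation}
Every unit vector of $\cH_{1,x}$ has the form $\theta_\zeta\omega$ with $|\zeta|=1$. Since $\theta_\xi$ and $\theta_\zeta$ commute,
\[
|\langle\theta_\zeta\omega,\theta_\xi^*e\rangle|
=\lambda^{-1}|\langle\theta_\xi^2\theta_\zeta\omega,\eta\rangle|
=\lambda^{-1}|\langle\theta_\zeta(\theta_\xi^2\omega),\eta\rangle|
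\le|\theta_\xi^2\omega|,
\]
where the last step is the definition of $\lambda$. This proves the claim.

Now take normal extensions of $\xi$, of $e$, and of $\eta^\vee:=\langle\,\cdot\,,\eta\rangle\in\cH_{3,x}^\vee$, and put
\[
\tilde G:=\frac{|\tilde\eta^\vee(\theta_{\tilde\xi}\tilde e)|^2}{|\tilde\xi|^2|\tilde e|^2|\tilde\eta^\vee|^2}.
\]
Then $\tilde G\le G$ with equality at $x$. The numerator is the squared modulus of a holomorphic function which does not vanish at $x$. Hence (\ref{eq:curv}), (\ref{eq:bisec}) and (\ref{eq:key}) give
\begin{align*}
\square_\xi\log\tilde G&=R_\xi(\xi)+R_\xi(e)-R_\xi(\eta)\\
&=(|\theta_\xi^2\omega|^2-2)+(\lambda^2-|\theta_\xi^*e|^2)+\lambda^2\ \ge\ 2G(x)-2.
\end{align*}
The first case of Lemma \ref{lem:max} finishes the proof.
\end{proof}

\subsection{A proof of Theorem \ref{thm:C}}
Suppose that $g$ is complete. Let $\widetilde X$ be the universal cover of $X$. We identify all fibers of $\cH$ over $\widetilde X$ with the space $V$ of flat sections, and fix an $h$-orthogonal decomposition $V=V^+\oplus V^-$ into a positive and a negative definite subspace. Let us consider
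\[
Y:=\{(x,l)\mid x\in\widetilde X,\ l\text{ is an $h$-positive line in }\cH_{0,x}\oplus\cH_{3,x}\}.
\]
This is a smooth bundle of complex hyperbolic spaces over $\widetilde X$, and
\begin{equation}\label{eq:dim}
\dim_{\mathbb{R}}Y=2\rk\cH_1+2\rk\cH_3=\dim_{\mathbb{R}}V^-.
\end{equation}

Take a point $(x,\mathbb{C}v)\in Y$ with $h(v,v)=1$. A tangent vector $a$ at this point is the velocity of a path $(x(s),\mathbb{C}v(s))$ with $v(0)=v$, $h(v(s),v(s))=1$ and $h(\dot v,v)=0$, where $\dot v\in V$ is the derivative at $s=0$. The vector $\dot v$ depends $\mathbb{R}$-linearly on $a$. We put
\[
\|a\|^2:=-h(\dot v,\dot v),
\]
which is independent of the phase of $v$.

\begin{lmm}\label{lem:spacelike}
The form $\|\cdot\|^2$ is a complete Riemannian metric on $Y$.
\end{lmm}
\begin{proof}
Write $v=\omega+\eta$ with $\omega\in\cH_0$ and $\eta\in\cH_3$, so that $|\omega|^2-|\eta|^2=1$. If $\xi$ is the $(1,0)$-part of the velocity of $x(s)$, then
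\[
\dot v=Dv+\theta_\xi\omega+\theta_\xi^*\eta.
\]
The three terms lie in $\cH_0\oplus\cH_3$, $\cH_1$ and $\cH_2$ respectively. By Proposition \ref{prp:schwarz},
\[
\|a\|^2=-h(Dv,Dv)+|\xi|^2|\omega|^2-|\theta_\xi^*\eta|^2\ \ge\ -h(Dv,Dv)+|\xi|^2.
\]
The vector $Dv$ lies in the orthogonal complement of $v$ in $\cH_0\oplus\cH_3$, which is negative definite. Hence $\|\cdot\|^2$ is positive definite.

Along a path, $D$-parallel transport identifies the fibers of $Y$ isometrically and preserves their centers $\cH_0$. Under this identification $-h(Dv,Dv)$ is the square of the hyperbolic speed. Therefore a path of finite length in $Y$ lies over a compact subset of $\widetilde X$ and stays at bounded hyperbolic distance from the centers. It is thus relatively compact, which proves completeness.
\end{proof}

Let $v^-$ be the component of $v$ in $V^-$. We define a smooth function $f\ge0$ on $Y$ by
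\[
f(x,\mathbb{C}v):=-h(v^-,v^-)\qquad(h(v,v)=1).
\]

\begin{lmm}\label{lem:morse}
The function $f$ has exactly one zero, and $Y$ is contractible.
\end{lmm}
\begin{proof}
Put $b:=\mathrm{Re}\,h$ and fix a point $(x,\mathbb{C}v)$ with $h(v,v)=1$. By Lemma \ref{lem:spacelike} and (\ref{eq:dim}), the vectors $\dot v$ form a maximal $b$-negative real subspace $W\subset V$. Its $b$-orthogonal complement $W^\perp$ is therefore positive definite, and it contains $v$. Write $v^-=w+w'$ with $w\in W$ and $w'\in W^\perp$. Since $b(w',v)=b(v^-,v)=-f$, the Cauchy-Schwarz inequality gives $b(w',w')\ge f^2$. As $df(a)=-2b(\dot v,w)$, we obtain
\begin{equation}\label{eq:grad}
\|df\|^2=-4b(w,w)=4(f+b(w',w'))\ge4f(1+f).
\end{equation}
Thus the critical points of $f$ are its zeros. They are nondegenerate minima, because the Hessian at a zero is $-2h(\dot v^-,\dot v^-)\ge2\|a\|^2$.

By (\ref{eq:grad}), the function $\sqrt f$ decreases at least at unit rate along a descending gradient line parametrized by arc length. Every such line has therefore finite length, and by completeness it converges to a zero of $f$. So $Y$ is the disjoint union of the basins of the zeros. These basins are open and contractible. Since $Y$ is connected, there is exactly one of them.
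\end{proof}

Now we can finish the proof of Theorem \ref{thm:C}. The space $\widetilde X$ is homotopy equivalent to $Y$, and hence contractible. If $\gamma\in\pi_1(X)$ has trivial monodromy, then $(x,l)\mapsto(\gamma x,l)$ is a diffeomorphism of $Y$ preserving $f$. It fixes the unique zero of $f$. Hence the deck transformation $\gamma$ has a fixed point, and $\gamma=1$. \qed

\section{Selberg local system on $M_{0,6}$}\label{sec:selberg}
From now on $X=M_{0,6}$, with $z_1=0$, $z_5=1$, $z_6=\infty$ and coordinates $x=(z_2,z_3,z_4)$. In this section we define $\cE$ and show that its pure part is of Calabi-Yau type.

\subsection{Cyclic covering of the space of binary cubics}
Let $P\cong\mathbb{P}^3$ be the projective space of cubics $c(u)=c_3u^3+c_2u^2+c_1u+c_0$, which we identify with $\mathrm{Sym}^3\mathbb{P}^1$. Let $\delta$ be the discriminant, a form of degree $4$. Put $\ell_i:=c(z_i)$ for $i\le5$, $\ell_6:=c_3$, and $\ell:=\ell_1\cdots\ell_6$. The plane $\{\ell_i=0\}$ is denoted by $L_i$. Then
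\[
U_x:=P\setminus\{\delta\ell=0\}
\]
is the space of unordered triples of distinct points in $\mathbb{P}^1\setminus\{z_1,\ldots,z_6\}$. The equation
\[
w^4=\delta\ell^2
\]
in the total space of $\cO(4)$ defines an \'etale $\mu_4$-covering $\widetilde U_x\to U_x$.

\begin{dfn}[Selberg local system]\normalfont
Let $\cE_x\subset H^3(\widetilde U_x,\mathbb{C})$ be the eigenspace on which $\mu_4$ acts as it does on $w^{-1}$. Let $\cH_x:=W_3\cE_x$ be its part of lowest weight.
\end{dfn}

Thus $\cE_x=H^3(U_x,\cK)$ for a local system $\cK$ of rank one, whose monodromy is $-1$ around each $L_i$ and a primitive fourth root of unity around $\{\delta=0\}$. The complex conjugate $\overline{\cE}_x$ is the eigenspace which corresponds to $w^{-3}$.

The family of these coverings is equisingular. Indeed, near a point of $P\times X$ we group the roots of the cubic into clusters, and measure the roots near $z_i$ by the coordinate $u-z_i$, or by $1/u$ if $i=6$. In the resulting \'etale coordinates, $\delta\ell^2$ is a unit times a function independent of $x$. So the normalization of $P\times X$ in the covering, together with its boundary, is \'etale locally a product with $X$. We apply the resolution of singularities which is functorial for smooth morphisms \cite[Chapter 3]{Kol}. It gives a smooth projective family of $\mu_4$-equivariant compactifications $Z_x\supset\widetilde U_x$ whose boundaries $\partial Z_x$ form a relative normal crossing divisor. The resolution changes nothing over
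\[
P^\circ:=P\setminus\mathrm{Sing}\{\delta\ell=0\}.
\]

Therefore the following facts hold for $\cE$ and for $\overline\cE$; see \cite[Section 3.2]{Del2} and \cite[Section 1.4]{Kat1}.
\begin{enumerate}
\item The spaces $\cE_x$ form a local system on $X$. The subsystem $\cH$, with the filtration induced by the Hodge filtration $F$ of $\cE$, is a polarized complex variation of Hodge structure of weight three. A square integrable holomorphic $3$-form in the eigenspace gives a class in $\cH_0$, whose Hodge norm is its $L^2$-norm up to a fixed constant.
\item The space $\Gr_F^p\cE_x$ is the corresponding eigenspace of $H^{3-p}(Z_x,\Omega^p(\log\partial Z_x))$. The map $\theta_\xi\colon F^3\cE_x\to\Gr^2_F\cE_x$ induced by the Gauss-Manin connection is the cup product with the Kodaira-Spencer class of $\xi$ in $H^1(Z_x,T(-\log\partial Z_x))$.
\end{enumerate}

\subsection{Rank of the Selberg local system}
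\begin{prp}\label{prp:rank}
We have $H^k(U_x,\cK)=0$ for $k\neq3$, and $\dim\cE_x=20$.
\end{prp}
\begin{proof}
The variety $U_x$ is affine, and its Euler characteristic is $(-4)(-5)(-6)/3!=-20$. So it suffices to prove the vanishing for $k\le2$.

Let $j\colon U_x\hookrightarrow P$ be the inclusion and let $i\in\{1,2\}$. Consider a cubic having $z_i$ as a root of multiplicity $r=1$ or $2$. Near it, $U_x$ is a product, one factor of which is the space of $r$ unordered points in a punctured disk around $z_i$. The circle acts on this factor by rotation, and the monodromy of $\cK$ along an orbit is $(-1)^r(\pm\sqrt{-1})^{r(r-1)}=-1$. Hence the stalk of $Rj_*\cK$ vanishes there. This shows that $Rj_*\cK|_{L_i}$ is supported at the point $p_i:=(u-z_i)^3$.

The complex $Rj_*\cK[3]$ is perverse and $P\setminus L_i$ is affine. Thus $H^k_c(P\setminus L_i,Rj_*\cK)=0$ for $k\le2$ by Artin's vanishing theorem \cite[Section 4.1]{BBD}. It follows that the restriction maps
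\begin{equation}\label{eq:restr}
H^k(U_x,\cK)\longrightarrow(R^kj_*\cK)_{p_i}\qquad(k\le2,\ i=1,2)
\end{equation}
are injective.

Now we fix the other points and move $z_3$ along a loop with winding number $1$ around $z_1$ and $0$ around $z_2$. In a small fixed ball around $p_i$, the covering becomes independent of $z_3$ after replacing $w$ by $w/\sqrt{\ell_3}$. Since $\ell_3(p_i)=(z_3-z_i)^3$, the loop acts on the target of (\ref{eq:restr}) by $-1$ for $i=1$ and by $1$ for $i=2$. Both maps are equivariant, so their source is zero.
\end{proof}

\subsection{Logarithmic forms}
Let $A_d$ be the space of forms of degree $d$ on $P$, and let $\mathrm{vol}$ be the standard generator of $\Omega_P^3(4)$. We consider the following $3$-forms on $\widetilde U_x$:
\[
\Omega:=\frac{\mathrm{vol}}{w},\qquad\Omega_Q:=\frac{Q\,\ell\,\mathrm{vol}}{w^3}\quad(Q\in A_2).
\]
Put $\Delta:=\prod_{a<b}(u_a-u_b)$ and $p(u):=\prod_{i\le5}(u-z_i)$. In terms of the roots of $c=\prod_a(u-u_a)$ we have $\delta=\Delta^2$ and $\mathrm{vol}=\pm\Delta\,du_1du_2du_3$. Hence, up to constants,
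\[
\Omega=\Delta^{1/2}\prod_ap(u_a)^{-1/2}du_a,\qquad\Omega_Q=Q\,\Delta^{-1/2}\prod_ap(u_a)^{-1/2}du_a.
\]
In particular $\Omega$ is the integrand of (\ref{eq:selberg}).

\begin{lmm}\label{lem:forms}
The form $\Omega$ is a nowhere vanishing holomorphic section of $\cH_0$, and after rescaling the polarization we have
\begin{equation}\label{eq:norm}
|\Omega|^2=\int_{\mathbb{C}^3}\frac{|\Delta|}{|p(u_1)p(u_2)p(u_3)|}.
\end{equation}
The forms $\Omega_Q$ have at most logarithmic poles on $Z_x$. In particular, $\dim F^3\overline\cE_x\ge10$.
\end{lmm}
\begin{proof}
The integrand in (\ref{eq:norm}) is $|\det(u_a^k/p(u_a))_{k,a}|$ with $k=0,1,2$, and each $u^k/p(u)$ is integrable on $\mathbb{C}$. This shows the first assertion.

On $(\mathbb{P}^1)^3$, the form $\Omega_Q$ has poles of order at most $1/2$ along the divisors $u_a=u_b$ and $u_a=z_i$, $i\le6$, and no other poles. Locally these divisors form a hyperplane arrangement, in which a flat of codimension $r\le3$ lies on at most $r(r+1)/2\le2r$ hyperplanes. Blowing up the flats in order of increasing dimension gives a log resolution. Along the exceptional divisor of a flat of codimension $r$, the order of $\Omega_Q$ is at least $(r-1)-2r/2=-1$. So the poles are at most logarithmic. This property does not depend on the normal crossing compactification, and it can be tested on a finite \'etale covering of $\widetilde U_x$, such as the one obtained by ordering the roots.
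\end{proof}

\subsection{Kodaira-Spencer map and Hodge numbers}
\begin{lmm}\label{lem:ks}
The map $T_{X,x}\to\Gr^2_F\cE_x$, $\xi\mapsto\theta_\xi\Omega$, is injective. The map $T_{X,x}\otimes A_2\to\Gr^2_F\overline\cE_x$, $\xi\otimes Q\mapsto\theta_\xi\Omega_Q$, has rank at least $6$.
\end{lmm}
\begin{proof}
Let us write these maps as $\kappa_d$, with source $T_{X,x}\otimes A_d$, for $d=0$ and $d=2$ respectively. Put $\mathfrak{sl}_2=H^0(\mathbb{P}^1,T_{\mathbb{P}^1})$ and
\[
M_d:=\mathrm{Coker}\Bigl(\mathfrak{sl}_2\otimes A_d\longrightarrow\bigoplus_{i=1}^6T_{z_i}\mathbb{P}^1\otimes H^0(L_i,\cO(d))\Bigr).
\]
Then $\dim M_0=3$ and $\dim M_2\ge36-30=6$. Since $T_{X,x}=\mathrm{Coker}(\mathfrak{sl}_2\to\bigoplus T_{z_i}\mathbb{P}^1)$, there is a natural surjection $T_{X,x}\otimes A_d\to M_d$. It suffices to show that this surjection kills $\mathrm{Ker}\,\kappa_d$.

We restrict all cohomology classes to the part of $Z_x$ over $P^\circ$. There $Z_x\to P$ is finite and branched along a smooth divisor, so the logarithmic tangent bundle of $Z_x$ is the pull-back of $T_{P^\circ}(-\log\delta\ell)$. The orders of the poles along $\{\delta=0\}$ and $L_i$ are $1/4$ and $1/2$ for $\Omega$, and $3/4$ and $1/2$ for $\ell\,\mathrm{vol}/w^3$. As these numbers lie between $0$ and $1$, the two forms identify the respective eigensheaves of logarithmic $3$-forms with $\cO_{P^\circ}(d)$. By contraction, the eigensheaves of logarithmic $2$-forms become $T_{P^\circ}(-\log\delta\ell)(d)$.

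Let $N_i$ be the normal bundle of $L_i\cap P^\circ$, and consider the exact sequence
\begin{equation}\label{eq:normal}
0\to T_{P^\circ}(-\log\delta\ell)(d)\to T_{P^\circ}(-\log\delta)(d)\to\bigoplus_iN_i(d)\to0.
\end{equation}
Moving $z_i$ moves the plane $L_i$, which gives an injective map $\nu_i\colon T_{z_i}\mathbb{P}^1\to H^0(N_i)$. The discriminant does not move. Hence the Kodaira-Spencer class of $\xi=(\xi_i)$ restricts, up to sign, to the image of $(\nu_i(\xi_i))_i$ under the connecting map of (\ref{eq:normal}) for $d=0$. Therefore, if $\sum_k\xi^{(k)}\otimes Q_k\in\mathrm{Ker}\,\kappa_d$, the section
\[
\Bigl(\sum_k\nu_i(\xi^{(k)}_i)\,Q_k\Bigr)_i
\]
lifts to a section of $T_{P^\circ}(-\log\delta)(d)$.

The action of $\mathrm{PGL}_2$ on cubics defines a map $\mathfrak{sl}_2\otimes\cO\to T_{P^\circ}(-\log\delta)$ of bundles of rank three. Its determinant is a section of $\cO(4-4)$, and it is nonzero because there is an open orbit. Since $P\setminus P^\circ$ has codimension two, the determinant is constant and the map is an isomorphism. By Hartogs' theorem our lift is thus an element of $\mathfrak{sl}_2\otimes A_d$. The normal component of $a\in\mathfrak{sl}_2$ along $L_i$ is $\nu_i(a(z_i))$. Cancelling the nonzero section $\nu_i$, we see that $\sum_k\xi^{(k)}\otimes Q_k$ vanishes in $M_d$, as desired.
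\end{proof}

\begin{prp}\label{prp:cy}
The variation $\cH$ is of Calabi-Yau type.
\end{prp}
\begin{proof}
Lemmas \ref{lem:forms} and \ref{lem:ks} give $\dim F^2\overline\cE_x\ge16$. The space $\overline\cH_x/F^2\overline\cH_x$ is isomorphic to the conjugate of $\cH_{0,x}\oplus\cH_{1,x}$, and it injects into $\overline\cE_x/F^2\overline\cE_x$. Hence Proposition \ref{prp:rank} shows that
\[
\rk\cH_0+\rk\cH_1\le20-16=4.
\]
On the other hand, $\Omega$ is a nonzero element of $\cH_{0,x}$, and the vectors $\theta_\xi\Omega$ span a three-dimensional subspace of $\cH_{1,x}$ by Lemma \ref{lem:ks}. So these vectors span $\cH_{0,x}$ and $\cH_{1,x}$.
\end{proof}

\section{Completeness of the Weil-Petersson metric}\label{sec:complete}
Let $g$ be the Weil-Petersson metric of $\cH$. We first estimate $g$ at the boundary up to powers of logarithms. Such an estimate is too weak to give completeness directly, but it allows us to apply the maximum principle, which then yields a sharp lower bound.

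\subsection{Orders along the boundary}
Let $\overline X=\overline M_{0,6}$. Its boundary is a normal crossing divisor whose components form two orbits under $\mathfrak{S}_6$, corresponding to the partitions $2+4$ and $3+3$ of the marked points. We fix a smooth Hermitian metric $g_0$ on the logarithmic tangent bundle of $\overline X$.

In local coordinates where the boundary is $t_1\cdots t_r=0$, put $\Lambda:=1+\sum_{a\le r}\bigl|\log|t_a|\bigr|$. A positive function $\varphi$ is called \emph{slow} near a boundary point if both $\varphi$ and $\varphi^{-1}$ are $O(\Lambda^C)$ there for some $C$. If $\varphi/\prod|t_a|^{m_a}$ is slow, we call $m_a$ the \emph{order} of $\varphi$ along $\{t_a=0\}$. When orders exist near every boundary point, they are constant along each boundary component.

Let us define a function $\Psi$ on $X$ by
\[
e^{-\Psi}:=|\Omega|^2\prod_{1\le i<j\le5}|z_i-z_j|^{3/5}.
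\]
By (\ref{eq:potential}) we have $\square_\xi\Psi=|\xi|^2$. Moreover $\Psi$, and hence $g$, is invariant under $\mathfrak{S}_6$. Indeed, for six finite points the symmetric expression
\[
\prod_{1\le i<j\le6}|z_i-z_j|^{3/5}\int_{\mathbb{C}^3}|\Delta|\prod_{a=1}^3\prod_{i=1}^6|u_a-z_i|^{-1}
\]
is invariant under every M\"obius transformation $\gamma$, because $|\gamma a-\gamma b|^2=|\gamma'(a)\gamma'(b)||a-b|^2$. By (\ref{eq:norm}) it becomes $e^{-\Psi}$ when $z_6$ is sent to $\infty$.

\begin{prp}\label{prp:orders}
Near every boundary point we have $g_0=O(\Lambda^C)\,g$ for some $C$. The function $e^{-\Psi}$ has positive order along every boundary component.
\end{prp}

For the proof we recall the standard description of $\cH$ near a boundary point. The local monodromies are quasi-unipotent, so they become unipotent after a substitution $t_a=s_a^{\,\nu}$, $a\le r$. We take $\nu$ even. Then the following hold.
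\begin{enumerate}
\item The Hodge filtration extends to a filtration of Deligne's canonical extension by subbundles \cite[Theorem 4.12]{Sch}. Thus $\cH_j$ extends to a bundle $\cH_j^{\mathrm{ext}}$, and $\theta$ extends to a holomorphic map
\begin{equation}\label{eq:ext}
T(-\log)\otimes\cH_0^{\mathrm{ext}}\longrightarrow\cH_1^{\mathrm{ext}}.
\end{equation}
\item The Hodge metric is bounded above and below by slow multiples of a smooth metric on the canonical extension \cite[Theorem 5.21]{CKS}. The same then holds on each $\cH_j^{\mathrm{ext}}$.
\item The algebraic section $\Omega$ is meromorphic in $\cH_0^{\mathrm{ext}}$, by the regularity of the Gauss-Manin connection \cite{Del1}.
\end{enumerate}
By Lemma \ref{lem:forms} and Proposition \ref{prp:cy}, neither $\Omega$ nor the determinant of (\ref{eq:ext}) vanishes on $X$. In local frames each of them is therefore a monomial in the $s_a$ times a unit. It follows that $e^{-\Psi}$ and $\det g/\det g_0$ have orders along all boundary components, and that
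\begin{equation}\label{eq:upper}
g=O(\Lambda^C)\,g_0.
\end{equation}
By symmetry, it is enough to compute the orders at one point which lies on components of both types.

\subsection{Asymptotics at a deepest cusp}
We use the coordinates $t_k:=z_{k+1}/z_{k+2}$, $k=1,2,3$, of $\overline X$ near $t=0$. The divisors $t_1=0$ and $t_3=0$ are of type $2+4$, and $t_2=0$ is of type $3+3$. Put $y_k:=-\log|t_k|$ and
\[
\phi_k(u):=\frac{z_{k+2}}{u(u-z_{k+1})(u-z_{k+2})}\qquad(k=1,2,3).
\]
The products $p\phi_k$ are the polynomials
\[
z_3(u-z_4)(u-z_5),\qquad z_4(u-z_2)(u-z_5),\qquad z_5(u-z_2)(u-z_3).
\]
Taking the determinant of their coefficients, we obtain
\begin{equation}\label{eq:det}
\det(\phi_k(u_a))=\frac{\pm m\,\Delta}{p(u_1)p(u_2)p(u_3)},\qquad m:=z_3z_4z_5(z_2-z_4)(z_3-z_5)(z_2-z_5).
\end{equation}
Up to units near $t=0$, we have
\begin{equation}\label{eq:monomials}
m=t_2t_3^3,\qquad\prod_{1\le i<j\le5}(z_i-z_j)=t_1t_2^3t_3^6.
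\end{equation}
In particular $\Omega':=m^{1/2}\Omega$ is single valued in the coordinates $s_k$.

\begin{lmm}\label{lem:asymp}
Near $t=0$ we have $|\Omega'|^2=6(2\pi)^3y_1y_2y_3+O(\Lambda^2)$.
\end{lmm}
\begin{proof}
Let $\psi_k$ be equal to $-u^{-2}$ on the annulus $|z_{k+1}|<|u|<|z_{k+2}|$ and to $0$ elsewhere. Its norm in $L^1(\mathbb{C})$ is $2\pi y_k$. We claim that $\phi_k-\psi_k$ is bounded in $L^1(\mathbb{C})$ for $|t_k|\le1/4$. After rescaling $u$ we may assume that $z_{k+2}=1$ and $z_{k+1}=t_k$. For $2|t_k|\le|u|\le1/2$ we have
\[
\phi_k-\psi_k=O(|u|^{-1}+|t_k||u|^{-3}).
\]
For $|u|\le2|t_k|$ we have $|\phi_k|\le2|u|^{-1}|u-t_k|^{-1}$, and for $|u|\ge1/2$ we have $|\phi_k|\le2|u|^{-2}|u-1|^{-1}$. These three bounds have bounded integrals over the respective regions, and so has $|\psi_k|$ over the last two. This proves the claim.

By (\ref{eq:norm}) and (\ref{eq:det}), $|\Omega'|^2$ is the norm of $\det(\phi_k(u_a))$ in $L^1(\mathbb{C}^3)$. By the claim and multilinearity, it differs by $O(\Lambda^2)$ from the norm of $\det(\psi_k(u_a))$. The latter equals $3!\prod_k2\pi y_k$, since the $\psi_k$ have disjoint supports.
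\end{proof}

\begin{lmm}\label{lem:cusp}
At $s=0$, the section $\Omega'$ generates $\cH_0^{\mathrm{ext}}$ and the map $(\ref{eq:ext})$ is an isomorphism.
\end{lmm}
\begin{proof}
By Lemma \ref{lem:asymp}, the meromorphic section $\Omega'$ has no poles. Thus we can write
\[
\Omega'=\exp\Bigl(\sum_k\frac{\log s_k}{2\pi\sqrt{-1}}N_k\Bigr)\omega(s).
\]
Here $\omega$ is a holomorphic function near $s=0$ with values in the space of multivalued flat sections. The logarithms of monodromy $N_k$ are commuting nilpotent operators which are skew-adjoint for $h$. Put $\omega_0:=\omega(0)$ and consider the polynomial
\[
\Pi(y):=h\Bigl(\exp\Bigl(\frac{\sqrt{-1}}{\pi\nu}\sum_ky_kN_k\Bigr)\omega_0,\ \omega_0\Bigr).
\]
If the $s_k$ are real and positive and $y$ tends to infinity along a ray in $\mathbb{R}_{>0}^3$, then $\omega(s)-\omega_0$ decays exponentially, and so $|\Omega'|^2=\Pi(y)+o(1)$. By Lemma \ref{lem:asymp}, the homogeneous part of $\Pi$ of highest degree is $6(2\pi)^3y_1y_2y_3$. In particular $\omega_0\neq0$, which is the first assertion.

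At $s=0$, the map (\ref{eq:ext}) sends $s_k\partial/\partial s_k\otimes\Omega'$ to $(2\pi\sqrt{-1})^{-1}N_k\omega_0$ modulo $\omega_0$. Suppose that $\sum a_kN_k\omega_0\in\mathbb{C}\omega_0$ with $a_k\in\mathbb{C}$. Then $\sum a_kN_k\omega_0=0$ by nilpotence, and hence $\sum a_k\partial\Pi/\partial y_k=0$. The part of highest degree gives $a_1y_2y_3+a_2y_1y_3+a_3y_1y_2=0$, so all $a_k$ vanish. Thus (\ref{eq:ext}) is injective at $s=0$, and both sides have rank three.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:orders}]
By Lemma \ref{lem:cusp}, the functions $\det g/\det g_0$ and $|\Omega'|$ are slow near $t=0$. Hence $\det g/\det g_0$ has order zero along every boundary component. Together with (\ref{eq:upper}), this gives the first assertion. By (\ref{eq:monomials}), the function $e^{-\Psi}$ is a slow multiple of
\[
|t_2t_3^3|^{-1}\,|t_1t_2^3t_3^6|^{3/5}=|t_1|^{3/5}|t_2|^{4/5}|t_3|^{3/5}
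\]
near $t=0$. So its orders are $3/5$ and $4/5$.
\end{proof}

\subsection{Comparison with hyperbolic metrics}
Let $\sigma(\lambda)|d\lambda|^2$ be the complete hyperbolic metric on $\mathbb{C}\setminus\{0,1\}$, normalized by $\partial_\lambda\partial_{\bar\lambda}\log\sigma=2\sigma$. It satisfies $\sigma=O(|\lambda|^{-2}+|\lambda-1|^{-2})$.

\begin{prp}\label{prp:complete}
Every regular map $\lambda\colon X\to\mathbb{C}\setminus\{0,1\}$ satisfies $\sigma(\lambda)|d\lambda|^2\le g$. In particular, $g$ is complete.
\end{prp}
\begin{proof}
Let $G(x)$ be the maximum of $\sigma(\lambda)|d\lambda(\xi)|^2$ over unit vectors $\xi\in T_{X,x}$. Suppose that $G(x)>0$ and that $\xi$ attains the maximum. For a normal extension $\tilde\xi$, put $\tilde G:=\sigma(\lambda)|d\lambda(\tilde\xi)|^2/|\tilde\xi|^2$. Then $\tilde G\le G$ with equality at $x$, and (\ref{eq:bisec}) gives
\[
\square_\xi\log\tilde G=2G(x)+R_\xi(\xi)\ge2G(x)-2.
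\]
The forms $d\lambda/\lambda$ and $d\lambda/(\lambda-1)$ are logarithmic on $\overline X$, so they are bounded for $g_0$. Proposition \ref{prp:orders} then shows that $G=O(\Lambda^C)$, that $\Psi$ is bounded from below, and that $Ge^{-\varepsilon\Psi}$ tends to $0$ at the boundary for every $\varepsilon>0$. Hence $G\le1$ by the second case of Lemma \ref{lem:max}.

The six functions $z_i$ and $z_i/z_j$, where $i,j\in\{2,3,4\}$ and $i<j$ for the ratios, define a proper map $X\to(\mathbb{C}\setminus\{0,1\})^6$. This map is Lipschitz and its target is complete. Therefore $g$ is complete.
\end{proof}

\section{Integral representations of mapping class groups}\label{sec:groups}
For the standard facts on mapping class groups used in this section we refer to \cite{FM}.

\subsection{A proof of Theorem \ref{thm:B}}
The eigenspace $\cE_x$ is defined over $\mathbb{Q}(\sqrt{-1})$. Its intersection with the image of $H^3(\widetilde U_x,\mathbb{Z}[\sqrt{-1}])$ is therefore a lattice preserved by the monodromy. This lattice is free of rank $20$ over $\mathbb{Z}[\sqrt{-1}]$ by Proposition \ref{prp:rank}. By Propositions \ref{prp:cy} and \ref{prp:complete}, the subsystem $\cH\subset\cE$ satisfies the hypotheses of Theorem \ref{thm:C}. Hence $\pi_1(X)=\PMod_{0,6}$ acts faithfully on $\cH_x$, and so on $\cE_x$. \qed

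\subsection{A proof of Theorem \ref{thm:A}}
By restriction of scalars, Theorem \ref{thm:B} gives an embedding $\rho\colon\PMod_{0,6}\hookrightarrow\mathrm{GL}_{40}(\mathbb{Z})$. A Dehn twist is conjugate to a loop around a boundary component of $\overline M_{0,6}$, so its image is quasi-unipotent by the monodromy theorem.

Inducing a faithful integral representation from a normal subgroup of finite index gives again a faithful integral representation. Its restriction to the subgroup is a direct sum of conjugates of the original one, so the quasi-unipotence of Dehn twists is preserved. Applying this to $\rho$ and to $\PMod_{0,6}\subset\Mod_{0,6}$, we obtain the assertion for $\Mod_{0,6}$.

The pure braid group on five strands is isomorphic to $\PMod_{0,6}\times\mathbb{Z}$. We represent the first factor by $\rho$ and the second by unipotent matrices in $\mathrm{SL}_2(\mathbb{Z})$, take the direct sum, and induce to $B_5$.

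Finally, by Birman-Hilden \cite{BH} there is an exact sequence
\[
1\longrightarrow\langle\iota\rangle\longrightarrow\Mod_{2,0}\longrightarrow\Mod_{0,6}\longrightarrow1,
\]
where $\iota$ is the hyperelliptic involution. The square of a Dehn twist maps to a power of a Dehn twist. In the symplectic representation $\Mod_{2,0}\to\mathrm{Sp}_4(\mathbb{Z})$, the involution $\iota$ acts by $-1$ and Dehn twists are unipotent. The direct sum of this representation and the one constructed for $\Mod_{0,6}$ is thus the desired embedding. \qed

\begin{rem}\label{rem:limit}\normalfont
By (\ref{eq:det}), the integrand of (\ref{eq:selberg}) is the square root of the determinant of a basis of integrable quadratic differentials on the punctured sphere. This description makes sense for any number $n\ge4$ of punctures and gives a variation of weight $n-3$; for $n=4$ it is the elliptic integral of Legendre. For $n\ge7$ our argument does not apply, because Proposition \ref{prp:schwarz} and Lemma \ref{lem:spacelike} use that the Hodge decomposition ends with $\cH_3$. We do not know whether $B_n$ is linear over $\mathbb{Z}$ for $n\ge6$.
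\end{rem}

\end{document}
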